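\documentclass[a4paper,11pt]{amsart}
\usepackage[english]{babel}
\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vf}{\varphi}
\newcommand{\pa}{\partial}
\newcommand{\pab}{\bar\partial}
\newcommand{\ovr}{\overline}
\newcommand{\cD}{\mathcal{D}}

\begin{document}

\title[Serrin's problem of arbitrary order]{Symmetry, linear stability and isoperimetry in Serrin's overdetermined problem of arbitrary order in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

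\begin{abstract}
Let $m$ be any positive integer and let $u$ solve
$$
(-\De)^m u=1 \ \mbox{ in } \ \Om,\qquad u=\pa_\nu u=\dots=\pa_\nu^{m-1}u=0 \ \mbox{ on } \ \Ga,
$$
where $\Om$ is a bounded plane domain with boundary $\Ga$ of class $C^{2m,\tau}$. We prove that, if $|\pa_\nu^m u|$ is constant on $\Ga$, then $\Om$ is a disk, and that this symmetry is linearly stable. For $m=1$ and $m=2$, the symmetry is due to Serrin and to Bennett. We make no assumption on the sign of $u$ or on the topology of $\Om$.
\par
The proof rests on a quadratic expression in the derivatives of $u$ that is subharmonic for every $m$. The same expression shows that the scale-invariant torsional rigidity of order $m$ increases along a Hele-Shaw flow. As a result we obtain Saint-Venant's inequality of every order: among all open plane sets of given area, the integral of $u$ is largest for the disk and, up to null sets, only for the disk.
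\end{abstract}

\maketitle

\section{Introduction}

In this paper we extend Serrin's symmetry theorem, its linear stability and the underlying isoperimetric inequality from the Laplacian to all of its powers, in the plane.
\par
Let $\Om$ be a bounded domain with smooth boundary $\Ga$ and inward unit normal $\nu$, and let $w$ be its \emph{torsion function}:
\begin{equation}\label{torsion}
-\De w=1 \ \mbox{ in } \ \Om,\qquad w=0 \ \mbox{ on } \ \Ga.
\end{equation}
Serrin \cite{Se} proved by the method of moving planes that $w_\nu$ can be constant only if $\Om$ is a ball. Weinberger \cite{We} gave a second proof, based on a subharmonic auxiliary function. Both proofs have been made quantitative. For the first, see \cite{ABR} and the paper of Ciraolo, Magnanini and Vespri \cite{CMV}, which is our starting point; there, the width $r_e-r_i$ of an annulus containing $\Ga$ is bounded linearly by the Lipschitz seminorm of the normal derivative. For the second, see \cite{Fe, MP}. Linear estimates in H\"older norms were obtained by linearization in \cite{GO}.
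\par
All the global arguments in these papers depend on the maximum principle for the equation at hand. It is natural to ask whether the symmetry itself does. The basic test is the problem
\begin{equation}\label{problem}
(-\De)^m u=1 \ \mbox{ in } \ \Om,\qquad u=\pa_\nu u=\dots=\pa_\nu^{m-1}u=0 \ \mbox{ on } \ \Ga,
\end{equation}
together with the overdetermining condition
\begin{equation}\label{over}
|\pa_\nu^m u|=\mbox{constant \ on } \ \Ga.
\end{equation}
For $m\ge2$ there is no comparison principle in general domains (see \cite{GGS}), and even the solution of \eqref{problem} may change sign (\cite{GS}). Nevertheless, Bennett \cite{Be} found an analogue of Weinberger's function for $m=2$ and proved that \eqref{over} forces $\Om$ to be a ball. Payne and Schaefer \cite{PS} studied this and other problems of low order by duality. We know of no result that covers an arbitrary order $m$, in any dimension larger than one.
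\par
Condition \eqref{over} says that $\Om$ is a critical point, at fixed volume, of the \emph{torsional rigidity of order $m$},
$$
T(\Om)=\int_\Om u\,dx .
$$
Thus there is a companion question: \emph{does the ball maximize $T$ among sets of given volume?} For $m=1$ this is Saint-Venant's conjecture, proved by P\'olya \cite{Po}. For $m=2$ it was proved only recently, by Ashbaugh, Bucur, Laugesen and Leylekian \cite{ABLL}. Those proofs use symmetrization, which does not preserve Sobolev spaces of higher order. To our knowledge, the question has been open for $m\ge3$.
\par
We answer both questions in the plane, for every $m$. In Theorem \ref{thm symmetry} we show that \eqref{problem}, \eqref{over} is solvable only in a disk. In Theorem \ref{thm stability} we obtain the counterpart of the estimate of \cite{CMV},
$$
r_e-r_i\le C\,[\pa_\nu^m u]_{\tau,\Ga},
$$
with a H\"older seminorm on the right-hand side. In Theorem \ref{thm saint venant} we prove that every open set $\Om\subset\RR^2$ of finite area satisfies
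\begin{equation}\label{SV}
T(\Om)\le\frac{|\Om|^{m+1}}{(m+1)\,(4\pi)^m\,(m!)^2},
\end{equation}
with equality only for disks, up to null sets. Equivalently,
$$
\Big(\int_{\RR^2}v\,dx\Big)^2\le\frac{|\Om|^{m+1}}{(m+1)\,(4\pi)^m\,(m!)^2}\int_{\RR^2}|D^mv|^2\,dx \quad\mbox{ for all } \ v\in H^m_0(\Om),
$$
and the constant is sharp.
\par
The three results come from one identity. With $\pa=\frac12(\pa_{x_1}-i\pa_{x_2})$ and $w$ as in \eqref{torsion}, it reads
\begin{equation}\label{identity}
\int_\Ga(\pa_\nu^m u)^2\,w_\nu\,dS-(m+1)\,T(\Om)=\frac{2^{2m+3}}{m+1}\int_\Om w\,|\pa^{m+1}u|^2\,dx .
\end{equation}
The weight is $w$, not $u$, so the right-hand side is non-negative whatever the sign of $u$. For $m=1$, \eqref{identity} is a form of the identity used in \cite{Fe, MP}. In general, we derive it from a function that plays the role of those of Weinberger and Bennett, and that is built from Lagrange's bilinear concomitants of $\pa^{m+1}$ and of its conjugate.
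\par
To pass from \eqref{identity} to \eqref{SV}, we read its left-hand side as a derivative. If $\Ga$ moves outwards with speed $w_\nu$, then \eqref{identity} says that $T(\Om)/|\Om|^{m+1}$ increases. This motion is a Hele-Shaw flow with a uniform source, and it turns every bounded set into an almost round one. We use its weak formulation by partial balayage (\cite{Sa, Gu}) and the generic regularity of free boundaries (\cite{Mo, FRS}). Hele-Shaw flows have been combined with Hadamard's variational formula before, in \cite{HJS}, to prove the positivity of certain biharmonic Green functions.
\par
Our method has two limitations. It uses the factorization $\De=4\pa\pab$, and we do not settle the case $m\ge3$ in three or more dimensions. Also, we only treat a constant right-hand side, whereas \cite{Se} and \cite{CMV} allow a general non-linearity when $m=1$.
\par
Section 2 contains the notation and a plan of the argument. In Section 3 we prove \eqref{identity} and two further lemmas. Section 4 is devoted to the flow and to \eqref{SV}. In Section 5 we prove symmetry and stability for Serrin's problem.

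\section{A path to symmetry: an auxiliary function and an expanding flow}

We fix an integer $m\ge1$ and a number $\tau\in(0,1)$. We identify $\RR^2$ with the complex plane of the variable $z$, so that $\pa=\pa/\pa z$, $\pab=\pa/\pa\bar z$ and $\De=4\pa\pab$. The disk of radius $r$ centered at the origin is $B_r$. We denote by $D^mv$ the tensor of all derivatives of order $m$ and by $|D^mv|$ its euclidean norm. By Plancherel's theorem,
\begin{equation}\label{plancherel}
\int_{\RR^2}|D^mv|^2\,dx=4^m\int_{\RR^2}|\pa^{m-k}\pab^{k}v|^2\,dx,\qquad v\in H^m(\RR^2),\quad 0\le k\le m .
\end{equation}
\par
For an open set $\Om\subset\RR^2$ of finite area, we define
\begin{equation}\label{def T}
T(\Om)=\sup\Big\{\int_\Om\big(2v-|D^mv|^2\big)\,dx:\ v\in H^m_0(\Om)\Big\}.
\end{equation}
Functions in $H^m_0(\Om)$ are real-valued and are extended by zero. The supremum is attained by the weak solution $u$ of \eqref{problem}, and
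$$
T(\Om)=\int_\Om u\,dx=\int_\Om|D^mu|^2\,dx .
$$
Clearly, $T$ is monotone with respect to inclusion. If $\Om$ is the increasing union of open sets $U^j$, then the solutions in $U^j$ are the orthogonal projections of $u$ onto $H^m_0(U^j)$. Hence they converge to $u$ in $H^m$, and $T(U^j)\to T(\Om)$. For the disk $B_r$, we have
\begin{equation}\label{disk}
u(x)=\frac{(r^2-|x|^2)^m}{4^m(m!)^2},\qquad T(B_r)=\frac{|B_r|^{m+1}}{(m+1)(4\pi)^m(m!)^2}.
\end{equation}
\par
We call $\Om$ \emph{regular} if it is a non-empty bounded open set, not necessarily connected, of class $C^{2m,\tau}$. In this case $u\in C^{2m,\tau}(\ovr\Om)$ (see \cite{ADN, GGS}). On $\Ga=\pa\Om$, all derivatives of $u$ of order less than $m$ vanish, and
\begin{equation}\label{def g}
D^mu=g\;\nu\otimes\dots\otimes\nu,\qquad\mbox{where}\quad g=\pa_\nu^mu .
\end{equation}
The torsion function $w$ is positive in $\Om$, $w_\nu$ is positive on $\Ga$, and $\int_\Ga w_\nu\,dS=|\Om|$. We set
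$$
\cD(\Om)=\frac{2^{2m+3}}{m+1}\int_\Om w\,|\pa^{m+1}u|^2\,dx .
$$
\par
The argument consists of six steps.
\begin{enumerate}[(i)]
\item We construct a subharmonic function $\Phi$ that equals $g^2$ on $\Ga$ and has integral $(m+1)T(\Om)$. This gives \eqref{identity}.
\item We compute the first variation of the energy under a deformation of $\Om$. Dilations yield a Pohozaev identity.
\item We show that $\pa^{m+1}u$ vanishes identically only in a disk.
\item We embed $\Om$ in an increasing family of sets $\Om_s$ of area $e^s|\Om|$. For almost every $s$, the set $\Om_s$ is smooth and advances at least with speed $w_\nu$.
\item By (i), (ii) and (iv), $e^{-(m+1)s}\,T(\Om_s)$ is non-decreasing. Since $\Om_s$ is almost a disk for large $s$, we obtain \eqref{SV}.
\item Under \eqref{over}, steps (i) and (ii) give $\cD(\Om)=0$, and (iii) gives symmetry. Stability follows by compactness and a linearization at the disk.
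\end{enumerate}

\section{The fundamental identity}

In this section we carry out steps (i)--(iii). For a smooth real function $u$, we define
\begin{equation}\label{def Phi}
\Phi=\frac{4^m}{m+1}\sum_{j,k=0}^m(-1)^{j+k}\,\big(\pa^{m-j}\pab^{k}u\big)\big(\pa^{j}\pab^{m-k}u\big).
\end{equation}
Conjugation exchanges the terms of indices $(j,k)$ and $(k,j)$, so $\Phi$ is real. For $m=1$ we find $\Phi=|Du|^2-u\De u$, which is Weinberger's function.

\begin{lm}\label{lemma Phi}
If $\De^{m+1}u=0$, then
$$
\De\Phi=\frac{2^{2m+3}}{m+1}\,|\pa^{m+1}u|^2 .
$$
\end{lm}

\begin{proof}
Let $a,\bar a$ denote the operators $\pa,\pab$ acting on the first factor of the product $u\cdot u$, and let $b,\bar b$ denote them acting on the second. These four operators commute. The sum in \eqref{def Phi} is obtained by applying to $u\cdot u$ the operator
$$
\Big(\sum_{j=0}^m(-1)^ja^{m-j}b^j\Big)\Big(\sum_{k=0}^m(-1)^k\bar a^{k}\bar b^{m-k}\Big).
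$$
By Leibniz's rule, applying $\pa\pab$ amounts to multiplying by $(a+b)(\bar a+\bar b)$. Both sums telescope, and we obtain
\begin{multline*}
\big(a^{m+1}+(-1)^mb^{m+1}\big)\big(\bar b^{m+1}+(-1)^m\bar a^{m+1}\big)\\
=(a\bar b)^{m+1}+(\bar ab)^{m+1}+(-1)^m\big[(a\bar a)^{m+1}+(b\bar b)^{m+1}\big].
\end{multline*}
Each of the first two terms gives $|\pa^{m+1}u|^2$. The last two give multiples of $u\,\De^{m+1}u=0$. Since $\De=4\pa\pab$, the lemma follows.
\end{proof}

The next result is \eqref{identity}.

\begin{lm}\label{lemma identity}
If $\Om$ is regular, then
\begin{equation}\label{fundamental}
\int_\Ga g^2\,w_\nu\,dS=(m+1)\,T(\Om)+\cD(\Om).
\end{equation}
\end{lm}

\begin{proof}
Let $\Phi$ be defined by the solution $u$ of \eqref{problem}. It is continuous on $\ovr\Om$ and smooth in $\Om$, and Lemma \ref{lemma Phi} applies to it.
\par
The two factors in the term $(j,k)$ of \eqref{def Phi} have orders $m-j+k$ and $m+j-k$. If $j\ne k$, one of these is less than $m$, and the term vanishes on $\Ga$. If $j=k$, the term is $|\pa^{m-k}\pab^ku|^2$, which equals $4^{-m}g^2$ on $\Ga$ by \eqref{def g}. Therefore
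$$
\Phi=g^2 \ \mbox{ on } \ \Ga.
$$
\par
Next we integrate each term over $\Om$. If $j\ge k$, we move $j-k$ derivatives $\pa$ from the second factor to the first. No boundary terms appear, because each would contain a derivative of $u$ of order less than $m$. By \eqref{plancherel},
$$
(-1)^{j+k}\int_\Om\big(\pa^{m-j}\pab^{k}u\big)\big(\pa^{j}\pab^{m-k}u\big)\,dx=\int_\Om|\pa^{m-k}\pab^ku|^2\,dx=4^{-m}\,T(\Om).
$$
The same value is found for $j<k$, by conjugation. There are $(m+1)^2$ terms, and hence
$$
\int_\Om\Phi\,dx=(m+1)\,T(\Om).
$$
\par
Finally, let $H$ be the harmonic function in $\Om$ that equals $g^2$ on $\Ga$. Then $H-\Phi$ is the Green potential of the non-negative function $\De\Phi$. Since $w$ is the Green potential of $1$, Tonelli's theorem and Green's formula give
$$
\int_\Om(H-\Phi)\,dx=\int_\Om w\,\De\Phi\,dx=\cD(\Om),\qquad \int_\Om H\,dx=\int_\Ga g^2\,w_\nu\,dS .
$$
This proves \eqref{fundamental}.
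\end{proof}

The following lemma contains the part of Hadamard's classical formula that we need, together with Pohozaev's identity.

\begin{lm}\label{lemma variation}
Let $\Om$ be regular and let $X$ be a smooth vector field on $\RR^2$. Then
\begin{equation}\label{hadamard}
T\big((I+hX)(\Om)\big)\ge T(\Om)-h\int_\Ga g^2\,X\cdot\nu\,dS+o(h) \quad\mbox{ as } \ h\to0 .
\end{equation}
Moreover,
\begin{equation}\label{pohozaev}
-\int_\Ga g^2\,x\cdot\nu\,dS=2(m+1)\,T(\Om).
\end{equation}
\end{lm}

\begin{proof}
For small $h$, the function $u^h=u\circ(I+hX)^{-1}$ is admissible in \eqref{def T} for the set $(I+hX)(\Om)$. Let $E(h)$ be the integral of $2u^h-|D^mu^h|^2$ over that set. Then $E(0)=T(\Om)$, and the left-hand side of \eqref{hadamard} is at least $E(h)$. With $\dot u=-X\cdot Du$, the transport formula gives
$$
E'(0)=2\int_\Om\big(\dot u-D^mu\cdot D^m\dot u\big)\,dx+\int_\Ga g^2\,X\cdot\nu\,dS .
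$$
On $\Ga$, the derivatives of $\dot u$ of order less than $m-1$ vanish, while $D^{m-1}\dot u=-g\,(X\cdot\nu)\,\nu\otimes\dots\otimes\nu$. Thus, if we integrate by parts $m$ times, only the first integration produces a boundary term:
$$
\int_\Om D^mu\cdot D^m\dot u\,dx=\int_\Om\dot u\,dx+\int_\Ga g^2\,X\cdot\nu\,dS .
$$
Hence $E'(0)=-\int_\Ga g^2\,X\cdot\nu\,dS$, and \eqref{hadamard} follows.
\par
For $X(x)=x$, scaling gives $E(h)=\big[2(1+h)^2-(1+h)^{2-2m}\big]T(\Om)$. So $E'(0)=2(m+1)T(\Om)$, which is \eqref{pohozaev}.
\end{proof}

Our last lemma requires no regularity, because we shall also use it in the case of equality in \eqref{SV}.

\begin{lm}\label{lemma rigidity}
Let $O\subset\RR^2$ be a non-empty connected open set of finite area. Suppose that $u\in H^m_0(O)$ satisfies $(-\De)^mu=1$ and $\pa^{m+1}u=0$ in $O$.
\par
Then $O$ coincides with a disk up to a null set, and $u$ is given by \eqref{disk}, up to a translation.
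\end{lm}

\begin{proof}
Since $u$ is real, also $\pab^{m+1}u=0$. Hence all derivatives of order $2m+1$ vanish, and $u$ agrees in $O$ with a real polynomial $p$ of degree at most $m$ in each of the variables $z$ and $\bar z$. Let $Z$ be the algebraic set where all derivatives of $p$ of order less than $m$ vanish.
\par
For $|\al|<m$, we have $\chi_O\,D^\al p=D^\al u\in H^1(\RR^2)$. Near each point outside $Z$, one of the functions $D^\al p$ does not vanish, and so $\chi_O$ is of class $H^1$ there. A characteristic function of class $H^1$ is locally constant almost everywhere. Therefore, up to a null set, $O$ is a union of components of $\RR^2\setminus Z$.
\par
As $0<|O|<\infty$, the set $Z$ cannot be finite. Thus it contains an arc of an irreducible real algebraic curve $\{P=0\}$. Since $p$ vanishes to order $m$ along that arc, $P^m$ divides $p$. A non-constant real polynomial has degree at least one in both $z$ and $\bar z$. By comparing degrees, we infer that $p$ is a constant multiple of $P^m$ and that
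$$
P=c_2\,z\bar z+c_1z+\bar c_1\bar z+c_0 .
$$
Here $c_2\ne0$, because $\De^mp\ne0$. Hence $Z$ is a circle and, up to a null set, $O$ is the disk it bounds. The equation $(-\De)^mp=1$ determines the multiple.
\end{proof}

\section{The isoperimetric inequality}

In this section we carry out steps (iv) and (v). Until Theorem \ref{thm saint venant}, $\Om$ is a non-empty bounded open set of class $C^\infty$.
\par
We recall the construction of partial balayage, which is an obstacle problem (see \cite{Sa, Gu}). For each $s\ge0$, there is a smallest non-negative continuous function $\psi_s$ on $\RR^2$ such that
\begin{equation}\label{obstacle}
\De\psi_s\le1-e^s\chi_\Om .
\end{equation}
It has compact support, it belongs to $W^{2,p}(\RR^2)$ for every $p<\infty$, and equality holds in \eqref{obstacle} where $\psi_s>0$. In particular, $\psi_0=0$. We set
$$
\Om_0=\Om,\qquad \Om_s=\{\psi_s>0\} \ \mbox{ for } \ s>0 .
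$$
By minimality, $\psi_s$ and $\Om_s$ can only increase if $\Om$ is enlarged. For $s>0$, $\psi_s$ is strictly superharmonic in $\Om$, and so $\Om\subset\Om_s$. Since $\De\psi_s=0$ almost everywhere on $\{\psi_s=0\}$, we have
\begin{equation}\label{balayage}
\De\psi_s=\chi_{\Om_s}-e^s\chi_\Om,\qquad\mbox{and hence}\qquad |\Om_s|=e^s|\Om| .
\end{equation}

\begin{lm}\label{lemma flow}
Let $s\ge0$ and $h>0$.
\begin{enumerate}[(a)]
\item If $\Om\subset B_\rho$ and $\pi r^2=e^s|\Om|$, then $\Om_s\subset B_{r+\rho}$.
\item We have $\psi_{s+h}\ge e^h\psi_s$ and $\Om_s\subset\Om_{s+h}$. Also, $\psi_s(x)$ is continuous in $(x,s)$.
\item Suppose that $U=\Om_s$ is of class $C^\infty$, let $w$ be its torsion function and let $0<\te<1$. Then, for all small $h$, $\Om_{s+h}$ contains the set
$$
U^h=U\cup\{y-t\,\nu(y):\ y\in\pa U,\ 0\le t<h\,\te\,w_\nu(y)\}.
$$
\end{enumerate}
\end{lm}

\begin{proof}
(a) Let
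$$
\eta(x)=\frac{|x|^2-r^2}4-\frac{r^2}2\log\frac{|x|}r \ \mbox{ in } \ B_r,\qquad \eta=0 \ \mbox{ elsewhere.}
$$
Then $\eta\ge0$ and $\De\eta=\chi_{B_r}-\pi r^2\delta_0$. The convolution $\eta*\chi_\Om/|\Om|$ is continuous and non-negative, satisfies \eqref{obstacle} and vanishes outside $B_{r+\rho}$. By minimality, it dominates $\psi_s$.
\par
(b) By \eqref{balayage}, the function $\zeta=\psi_{s+h}-e^h\psi_s$ satisfies
\begin{equation}\label{zeta}
\De\zeta\le1-e^h\chi_{\Om_s} \ \mbox{ in } \ \RR^2,\qquad \zeta\ge0 \ \mbox{ outside } \ \Om_s .
\end{equation}
Hence $\zeta>0$ in $\Om_s$, which gives the first two assertions. The difference $\psi_{s+h}-\psi_s$ is non-negative and vanishes outside $\Om_{s+h}$. In $\Om_{s+h}$, its Laplacian is at least $-(e^{s+h}-e^s)$. By (a) and the maximum principle, it is at most $Ch$ for bounded $s$ and $h$.
\par
(c) Let $d$ be the signed distance from $\pa U$, positive outside $U$. Choose a positive smooth function $\si$ on $\RR^2$ such that $\si(y-t\nu(y))=\te\,w_\nu(y)$ for $y\in\pa U$ and small $|t|$. Define
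$$
\beta=\begin{cases}
\te^{1/3}\,h\,w+\frac12\,\te^{-1/3}\,h^2\si^2 &\mbox{ in } \ U,\\[3pt]
\frac12\,\te^{-1/3}\,(h\si-d)^2 &\mbox{ in } \ U^h\setminus U .
\end{cases}
$$
This function is Lipschitz continuous, positive in $U^h$ and zero on $\pa U^h$. For small $h$, we have
\begin{align*}
&\De\beta=-\te^{1/3}h+O(h^2)\ge1-e^h &&\mbox{ in } \ U,\\
&\De\beta=\te^{-1/3}+O(h)\ge1 &&\mbox{ in } \ U^h\setminus\ovr U .
\end{align*}
On $\pa U$, the outward normal derivative of $\beta$ equals $-\te^{1/3}h\,w_\nu$ from inside and $-\te^{2/3}h\,w_\nu$ from outside. Its jump is thus positive. Therefore $\De\beta\ge1-e^h\chi_U$ in $U^h$, in the sense of distributions.
\par
By \eqref{zeta}, $\zeta-\beta$ is superharmonic in $U^h$ and non-negative on $\pa U^h$. We conclude that $\psi_{s+h}\ge\zeta\ge\beta>0$ in $U^h$.
\end{proof}

The flow may develop singularities and change its topology. To deal with this, we use the planar case of \cite[Theorem 1.1]{FRS}, which goes back to Monneau \cite{Mo}. It can be stated as follows.
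\par
\emph{Let $B\subset\RR^2$ be a disk and $J$ a compact interval. Let $v\in C(\ovr B\times J)$ be non-negative and non-decreasing in $s\in J$, with $\De v(\cdot,s)=\chi_{\{v(\cdot,s)>0\}}$ in $B$. Suppose that, for every $s$ and every compact set $F\subset\pa B\cap\{v(\cdot,s)>0\}$, there is $c>0$ such that $v(\cdot,s')-v(\cdot,s)\ge c\,(s'-s)$ on $F$ for all $s'>s$. Then, for almost every $s$, all free boundary points of $v(\cdot,s)$ in $B$ are regular. That is, near each of them the free boundary is a $C^\infty$ curve and the positivity set lies on one side of it.}

\begin{lm}\label{lemma generic}
For almost every $s>0$, the set $\Om_s$ is of class $C^\infty$.
\end{lm}

\begin{proof}
By Lemma \ref{lemma flow}(c) with $s=0$, and by (b), we have $\ovr\Om\subset\Om_s$ for every $s>0$. Thus $\pa\Om_s$ lies in $\RR^2\setminus\ovr\Om$, where $\De\psi_s=\chi_{\{\psi_s>0\}}$. By Lemma \ref{lemma flow}(b), $\psi_s(x)$ is continuous and $\psi_{s'}-\psi_s\ge(s'-s)\,\psi_s$ for $s'>s$.
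\par
Hence the theorem just quoted applies to every disk with closure in $\RR^2\setminus\ovr\Om$ and every compact interval in $(0,\infty)$. Countably many of them cover $(\RR^2\setminus\ovr\Om)\times(0,\infty)$.
\end{proof}

We can now prove the monotonicity of the rescaled torsional rigidity.

\begin{theorem}\label{thm monotone}
Let $\Om$ be a non-empty bounded open set of class $C^\infty$, and let $B$ be a disk with the same area. Then $e^{-(m+1)s}\,T(\Om_s)$ is non-decreasing in $s$, and it does not exceed $T(B)$.
\par
Moreover, there is a measurable function $\ep(s)\ge0$ such that
\begin{equation}\label{deficit}
\cD(\Om_s)\le\ep(s)\,T(\Om_s) \ \mbox{ for a.e. } s>0,\qquad \int_0^\infty\ep(s)\,ds\le\log\frac{T(B)}{T(\Om)} .
\end{equation}
\end{theorem}

\begin{proof}
The function $L(s)=\log T(\Om_s)$ is non-decreasing. Let $s$ be a point of differentiability of $L$ at which $U=\Om_s$ is of class $C^\infty$. By Lemma \ref{lemma generic}, almost every $s$ has these properties.
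\par
Fix $\te\in(0,1)$ and let $X$ be a smooth vector field that equals $-\te\,w_\nu\,\nu$ on $\pa U$. For small $h>0$, the set $U^h$ of Lemma \ref{lemma flow}(c) is $(I+hX)(U)$. By \eqref{hadamard},
$$
T(\Om_{s+h})\ge T(U^h)\ge T(U)+h\,\te\int_{\pa U}g^2\,w_\nu\,dS+o(h).
$$
We let first $h\to0$ and then $\te\to1$. By \eqref{fundamental}, we obtain
$$
\ep(s):=L'(s)-(m+1)\ge\frac{\cD(\Om_s)}{T(\Om_s)}\ge0 .
$$
The increment of a non-decreasing function is at least the integral of its derivative. Hence, for $0\le s_1<s_2$,
$$
\big[L(s_2)-(m+1)s_2\big]-\big[L(s_1)-(m+1)s_1\big]\ge\int_{s_1}^{s_2}\ep(s)\,ds\ge0 .
$$
\par
It remains to bound the limit at infinity. Let $R$ be the radius of $B$ and let $\Om\subset B_\rho$. By Lemma \ref{lemma flow}(a), $\Om_s$ is contained in a disk of radius $e^{s/2}R+\rho$. Thus \eqref{disk} gives
$$
e^{-(m+1)s}\,T(\Om_s)\le\big(1+e^{-s/2}\rho/R\big)^{2m+2}\,T(B),
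$$
and the right-hand side tends to $T(B)$ as $s\to\infty$.
\end{proof}

We conclude this section with Saint-Venant's inequality of order $m$.

\begin{theorem}[Isoperimetry]\label{thm saint venant}
Let $m\ge1$, let $\Om\subset\RR^2$ be a non-empty open set of finite area and let $B$ be a disk with $|B|=|\Om|$. Then
$$
T(\Om)\le T(B).
$$
If equality holds, then $\Om$ coincides with a disk up to a null set.
\end{theorem}

\begin{proof}
Write $\Om$ as an increasing union of non-empty bounded open sets $U^j$ of class $C^\infty$. By Theorem \ref{thm monotone}, $T(U^j)\le T(B)$, and the inequality follows as $j\to\infty$.
\par
Suppose now that $T(\Om)=T(B)$. Let $U^j_s$ be the flow starting from $U^j$, and let $\ep_j$ be the corresponding function in \eqref{deficit}. The sets $U^j_s$ increase with $j$. Their union $O_s$ contains $\Om$ and, by \eqref{balayage} and Theorem \ref{thm monotone}, it satisfies
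\begin{equation}\label{Os}
|O_s|=e^s|B|,\qquad T(U^j_s)\le e^{(m+1)s}\,T(B),\qquad T(O_s)=e^{(m+1)s}\,T(B).
\end{equation}
Also, $\int_0^\infty\ep_j\,ds\to0$. By Fatou's lemma, for almost every $s>0$ all the sets $U^j_s$ are smooth and $\liminf_j\cD(U^j_s)=0$.
\par
Fix such an $s$. The solutions of \eqref{problem} in $U^j_s$ converge in $H^m$ to the solution $u$ in $O_s$. The torsion functions of $U^j_s$ increase with $j$, so they are eventually bounded away from zero on each compact subset of $O_s$. It follows that $\pa^{m+1}u=0$ in $O_s$.
\par
By Lemma \ref{lemma rigidity}, each component of $O_s$ is a disk up to a null set and contributes to $T(O_s)$ the amount in \eqref{disk}. Since $m+1>1$, \eqref{Os} is possible only if there is a single component. Hence, up to a null set, $\Om$ is contained in a disk of area $e^s|\Om|$. We conclude by letting $s$ tend to $0$.
\end{proof}

\section{Serrin's problem}

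We now turn to the overdetermined problem \eqref{problem}, \eqref{over}. We treat symmetry first, since the proof of stability relies on it.

\begin{theorem}[Symmetry]\label{thm symmetry}
Let $m\ge1$ and let $\Om\subset\RR^2$ be a bounded domain with boundary $\Ga$ of class $C^{2m,\tau}$, $0<\tau<1$. Let $u$ be the solution of \eqref{problem} and suppose that \eqref{over} holds.
\par
Then $\Om$ is a disk and, up to a translation, $u$ is given by \eqref{disk}.
\end{theorem}

\begin{proof}
Let $g^2=c$ on $\Ga$. Since $-\int_\Ga x\cdot\nu\,dS=2|\Om|$, Pohozaev's identity \eqref{pohozaev} gives
$$
(m+1)\,T(\Om)=c\,|\Om|=\int_\Ga g^2\,w_\nu\,dS .
$$
By \eqref{fundamental}, $\cD(\Om)=0$. As $w>0$ in $\Om$, we have $\pa^{m+1}u=0$. By Lemma \ref{lemma rigidity}, $\Om$ is a disk up to a null set. Being regular, it is a disk.
\end{proof}

To state the stability estimate, we set
$$
[g]_{\tau,\Ga}=\sup_{\substack{x,y\in\Ga\\ x\ne y}}\frac{|g(x)-g(y)|}{|x-y|^\tau}.
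$$
We say that $\Om$ is \emph{$K$-regular} if its diameter is at most $K$ and if, in the disk of radius $1/K$ about any point of $\Ga$, it is the subgraph of a function with $C^{2m,\tau}$-norm at most $K$, in suitable cartesian coordinates.

\begin{theorem}[Stability]\label{thm stability}
Let $m\ge1$, let $\Om\subset\RR^2$ be a $K$-regular domain and let $u$ be the solution of \eqref{problem}.
\par
There are two concentric disks, of radii $r_i$ and $r_e$, the first contained in $\Om$ and the second containing it, such that
\begin{equation}\label{stability}
r_e-r_i\le C\,[\pa_\nu^mu]_{\tau,\Ga}.
\end{equation}
The constant $C$ depends only on $m$, $\tau$ and $K$.
\end{theorem}

\begin{proof}
Suppose that, for every $j$, there is a $K$-regular domain $\Om_j$ for which \eqref{stability} fails with $C=j$. Since we can always achieve $r_e-r_i\le K$, we have $[g_j]_{\tau,\Ga_j}\to0$.
\par
By Schauder's estimates, the solutions $u_j$ are uniformly bounded in $C^{2m,\tau}(\ovr\Om_j)$. Up to translations and a subsequence, the domains and the solutions converge in $C^{2m}$. The limit is a regular domain satisfying \eqref{over}, and so it is a disk by Theorem \ref{thm symmetry}. After translations and bounded dilations, we may assume that $\Om_j$ has area $\pi$ and barycenter $0$.
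\par
We drop the index $j$ and use polar coordinates $(r,\vartheta)$. Then $\Ga=\{r=1+\vf(\vartheta)\}$ and
$$
\ep=\|\vf\|_{m,\tau}\to0,
$$
where $\|\cdot\|_{k,\tau}$ is the norm of $C^{k,\tau}$. The conditions on area and barycenter imply that the Fourier coefficients of $\vf$ satisfy
\begin{equation}\label{modes}
|\hat\vf(0)|+|\hat\vf(1)|+|\hat\vf(-1)|\le C\,\|\vf\|_\infty^2 .
\end{equation}
We shall reach a contradiction by showing that $\|\vf\|_{1,\tau}\le C\,[g]_{\tau,\Ga}$ for small $\ep$.
\par
Let $u_0$ be the polynomial in \eqref{disk} for the unit disk, and set $\gamma=\pa_r^mu_0(1)\ne0$. Expanding $(1-r^2)^m$ at $r=1$, we find that
\begin{equation}\label{u0}
\pa_r^{m+1}u_0(1)=\tfrac12\,m(m+1)\,\gamma .
\end{equation}
Let $\Theta(x)=(1+\xi(r)\vf(\vartheta))\,x$, where $\xi$ is a fixed smooth function that vanishes near $0$ and equals $1$ near $1$. This map sends $B_1$ onto $\Om$ and differs from the identity by $O(\ep)$ in $C^{m,\tau}$. Define $V=(u-u_0)\circ\Theta$. Since $\De^m(u-u_0)=0$ in $\Om$, a change of variables in the weak formulation gives
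$$
\De^mV=\sum_{|\al|\le m}D^\al f_\al \ \mbox{ in } \ B_1,\qquad \|f_\al\|_{0,\tau}\le C\ep\,\|V\|_{m,\tau}.
$$
\par
On $\pa B_1$, for $0\le k<m$, we have
$$
\pa_r^kV=-(1+\vf)^k\,(\pa_r^ku_0)(1+\vf)=\vf^{m-k}\,b_k(\vf),
$$
where the $b_k$ are polynomials and $b_{m-1}(0)=-\gamma$. We use the product inequality $\|f_1f_2\|_{k,\tau}\le C(\|f_1\|_\infty\|f_2\|_{k,\tau}+\|f_1\|_{k,\tau}\|f_2\|_\infty)$ to obtain
$$
\sum_{k\le m-2}\|\pa_r^kV\|_{m-k,\tau}+\|\pa_r^{m-1}V+\gamma\vf\|_{1,\tau}\le C\ep\,\|\vf\|_{1,\tau} \quad\mbox{ on } \ \pa B_1 .
$$
\par
Let $V_1$ solve $\De^mV_1=0$ in $B_1$, with $\pa_r^kV_1=0$ for $k\le m-2$ and $\pa_r^{m-1}V_1=-\gamma\vf$ on $\pa B_1$. We apply Schauder's estimate for equations in divergence form (\cite[Section 9]{ADN}): if $W\in C^{m,\tau}(\ovr B_1)$ and $\De^mW=\sum_{|\al|\le m}D^\al f_\al$, then
$$
\|W\|_{m,\tau}\le C\Big(\sum_{|\al|\le m}\|f_\al\|_{0,\tau}+\sum_{k<m}\|\pa_r^kW\|_{C^{m-k,\tau}(\pa B_1)}\Big).
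$$
No term of lower order is needed, because the Dirichlet problem has a unique solution. For $W=V$ and small $\ep$, we get $\|V\|_{m,\tau}\le C\|\vf\|_{1,\tau}$. For $W=V-V_1$, we then get
\begin{equation}\label{error}
\|V-V_1\|_{m,\tau}\le C\ep\,\|\vf\|_{1,\tau}.
\end{equation}
\par
The function $V_1$ is explicit:
$$
V_1=-\frac{\gamma\,(r^2-1)^{m-1}}{2^{m-1}(m-1)!}\sum_{\ell\in\mathbb{Z}}\hat\vf(\ell)\,r^{|\ell|}e^{i\ell\vartheta}.
$$
Thus, if $\La$ denotes the Fourier multiplier $|\ell|$, we have
\begin{equation}\label{V1}
\pa_r^mV_1=-m\gamma\,\big(\tfrac{m-1}2+\La\big)\vf \quad\mbox{ on } \ \pa B_1 .
\end{equation}
On the other hand, by \eqref{def g}, on $\pa B_1$ we have
$$
(g\circ\Theta)\,\Big(\frac{-(1+\vf)}{\sqrt{(1+\vf)^2+(\vf')^2}}\Big)^m=(\pa_r^mu)\circ\Theta=(\pa_r^mu_0)(1+\vf)+(1+\vf)^{-m}\,\pa_r^mV .
$$
Together with \eqref{u0}, \eqref{error} and \eqref{V1}, this gives
\begin{equation}\label{linearized}
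\big\|(-1)^m\,g\circ\Theta-\gamma+m\gamma\,(\La-1)\vf\big\|_{0,\tau}\le C\ep\,\|\vf\|_{1,\tau}.
\end{equation}
\par
The operator $\La-1$ is an isomorphism from $C^{1,\tau}$ to $C^{0,\tau}$ on the functions whose Fourier coefficients of order $0$ and $\pm1$ vanish. Indeed, it is injective there, and it is a compact perturbation of $\La$, which is an isomorphism by Privalov's theorem on conjugate functions. Hence \eqref{modes} and \eqref{linearized} yield
$$
\|\vf\|_{1,\tau}\le C\,[g]_{\tau,\Ga}+C\ep\,\|\vf\|_{1,\tau}.
$$
For small $\ep$ we absorb the last term. Taking $r_i=1+\min\vf$ and $r_e=1+\max\vf$, we obtain \eqref{stability} with a constant independent of $j$, which is a contradiction.
\end{proof}

\begin{remark}
The linear rate in \eqref{stability} is optimal. For $\vf=t\cos2\vartheta$, both sides have the order of $t$ as $t\to0^+$, by \eqref{linearized}. Moreover, the seminorm in \eqref{stability} is bounded by a constant times the Lipschitz seminorm used in \cite{CMV}.
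\end{remark}

\end{document}
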